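\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\Tr}{{\mathcal T}}
\newcommand{\oo}{{\mathfrak o}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fc}{{\mathfrak c}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\Nm}{{\mathrm N}}
\newcommand{\nrd}{\operatorname{nrd}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\re}{\operatorname{Re}}
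\newcommand{\im}{\operatorname{Im}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\Cl}{\operatorname{Cl}}

\begin{document}

\title[Failure of the CLT on arithmetic surfaces]
{Failure of the Central Limit Theorem for linear eigenvalue statistics on arithmetic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Smooth counts of Laplace eigenvalues in short windows have been conjectured to have Gaussian fluctuations at high energy on any fixed compact hyperbolic surface. We show that this is false for every surface derived from a quaternion algebra. For a window of width $1/L$ at a random height of size $T$, the Central Limit Theorem holds when $L\to\infty$ with $L=o(\log T)$, but fails when $L=\alpha\log T$ with $1<\alpha<2$. On a congruence surface the fluctuation, divided by its standard deviation, then tends to zero in probability. The cause is a multiplicative structure in the length spectrum, which gives rise to critical multiplicative chaos.
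\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a compact hyperbolic surface, and write its Laplace eigenvalues as $1/4+r_j^2$. Following \cite{RGOE,RW}, we count the $r_j$ within distance about $1/L$ of a height $\tau$ by the linear statistic
\[
N_{L,\tau}=\sum_{j\ge0} f\big(L(r_j-\tau)\big)+f\big(L(r_j+\tau)\big).
\]
We assume that $\widehat f(u)=\frac1{2\pi}\int f(x)e^{-ixu}dx$ is real, even, of class $C^3$, supported in $[-1,1]$, and positive and non-increasing on $[u_0,1)$ for some $0<u_0<1$. The standard bump function $\exp(-1/(1-u^2))$ is an example. The contribution of Weyl's law is
\[
\overline N_{L,\tau}=\frac{\area(X)}{2\pi}\int_{-\infty}^\infty f\big(L(r-\tau)\big)\,r\tanh(\pi r)\,dr .
\]
We keep $X$ fixed, choose $\tau$ uniformly in $[T,2T]$, denote the average by $\E_T$, and put
\[
\sigma^2=\E_T\big(N_{L,\tau}-\overline N_{L,\tau}\big)^2,\qquad
Z=\frac{N_{L,\tau}-\overline N_{L,\tau}}{\sigma}.
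\]

Rudnick and Wigman \cite{RW} proved a Central Limit Theorem for $N_{L,\tau}$ when it is the surface that is random, its genus tending to infinity before $L$ does. The variance in that setting is the GOE variance \cite{RGOE}. Their motivation was the conjecture, going back to Aurich and Steiner \cite{AS}, that the fluctuations at high energy are Gaussian on any fixed surface. The window contains about $T/L$ eigenvalues, so we read the conjecture as follows: if $T\to\infty$, $L\to\infty$ and $L=o(T)$, then for bounded continuous $h$,
\begin{equation}\label{eq:CLT}
\E_T\,h(Z)\longrightarrow\frac1{\sqrt{2\pi}}\int_{-\infty}^\infty h(x)e^{-x^2/2}dx .
\end{equation}
Arithmetic surfaces are known to have an anomalously large variance \cite{LS}, but they are not excluded from this conjecture. In fact the rigorous evidence for \eqref{eq:CLT} comes from them. For the modular surface, Rudnick \cite{RCLT} proved \eqref{eq:CLT} when $L=o(\log T)$, and computed the variance for $L\le(2-\varepsilon)\log T$ (in our normalization).

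In this paper we disprove \eqref{eq:CLT}. By an \emph{arithmetic surface} we always mean a compact surface derived from a quaternion algebra over a totally real field; see \S\ref{sec:gen} for this and for the notion of a \emph{congruence surface}. The Klein quartic is an example of both.

\begin{thm}\label{thm:main}
Let $X$ be an arithmetic surface and $\varepsilon>0$. Let $T\to\infty$ with
\begin{equation}\label{eq:range}
L\ge(1+\varepsilon)\log T,\qquad 2\log T-L\to\infty .
\end{equation}

i) There is $c=c(X)>0$ such that every limiting distribution of $Z$ has second moment at most $1-c$. In particular \eqref{eq:CLT} fails along every subsequence.

ii) If $X$ is a congruence surface then $\E_T|Z|\to0$. Thus for all bounded continuous $h$,
\[
\E_T\,h(Z)\longrightarrow h(0).
\]
\end{thm}

So on a congruence surface, asymptotically all of the variance is carried by a vanishing proportion of the energies. Part (ii) also holds for the modular surface, see the remark at the end of \S\ref{sec:reduction}. In wider windows the same surfaces do obey the conjecture:

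\begin{thm}\label{thm:wide}
Let $X$ be an arithmetic surface. If $L\to\infty$ and $L=o(\log T)$, then \eqref{eq:CLT} holds.
\end{thm}

When $\widehat f$ vanishes to finite order at the end of its support, we can show that both thresholds $\log T$ and $2\log T$ in Theorem~\ref{thm:main}(ii) are sharp, and that at the second one no change of normalization restores a Gaussian law.

\begin{thm}\label{thm:sharp}
Assume in addition that $\widehat f(u)\sim a(1-u)^m$ as $u\uparrow1$, for some $a,m>0$, as is the case for $\widehat f(u)=(1-u^2)_+^4$.

i) Let $X$ be an arithmetic surface. If $L\to\infty$ and $L\le(1-\varepsilon)\log T$, then $\liminf\E_T|Z|>0$.

ii) Let $X$ be a congruence surface and $L=2\log T-A$, with $A$ fixed and sufficiently large. Then every limiting distribution of $Z$ has mean zero and variance one, and is not Gaussian. Hence there are no constants $a_T,b_T$ for which $a_TZ+b_T$ has a non-degenerate Gaussian limit, even along a subsequence.
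\end{thm}

The mechanism is as follows. The lengths of closed geodesics on an arithmetic surface have the form $\ell_t=2\log t+O(t^{-2})$, where the trace $t$ is an algebraic integer. The numbers $\ell_t$ satisfy very few linear relations, which gives Theorem~\ref{thm:wide}. But once $t$ is well beyond $\sqrt T$, the phase $e^{i\tau\ell_t}$ in the trace formula cannot be told apart from $t^{2i\tau}$, which is multiplicative in $t$. The fluctuation then resembles a zeta sum $\sum_{n\le x}n^{2i\tau}$ with almost periodic coefficients. Harper discovered that zeta sums are typically $o(\sqrt x)$, first in the random model, where this was Helson's conjecture \cite{H1}, and then for the sums themselves \cite{H2}; see also \cite{GW}.

We need such a statement for sums over the integers of a number field, with weights that are neither multiplicative nor invariant under units. We prove it by showing that the mean square of the sum, viewed as a measure on an infinite torus, has only singular limits. The ideas of conditioning on the small primes and imposing a barrier are Harper's, and the passage to a tilted measure is a classical way to prove degeneracy of a critical cascade, cf.\ \cite{KP,Lyons}. The almost periodicity of the length multiplicities was predicted for the modular group in \cite{BLS} and proved by Peter \cite{Peter}, with extensions over $\Q$ in \cite{Luk,Has}. We prove it for all congruence surfaces over totally real fields.

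Our results do not bear on generic surfaces, where random models support the conjecture \cite{RW,Maoz,Moy}, nor on the conjecture of \cite{ABS} about the remainder in the unsmoothed Weyl law. We do not know whether \eqref{eq:CLT} holds for $L=\alpha\log T$ with $0<\alpha<1$, and we do not determine the typical size of $Z$ in the range \eqref{eq:range}.

\section{Background on arithmetic surfaces}

\subsection{Generalities}\label{sec:gen}
Our reference for quaternion algebras is \cite{Voight}. Let $K\subset\R$ be a totally real field of degree $d$, with ring of integers $\oo$ and discriminant $D_K$. For $t\in K$ let $t'=(t^{(2)},\dots,t^{(d)})\in\R^{d-1}$ be the vector of its other conjugates. When $d=1$, everything involving $t'$ is to be omitted. We write $\Nm$ for the absolute norm.

Let $B$ be a quaternion division algebra over $K$, split at the given real place and ramified at the other real places. The elements of reduced norm one in a maximal order $\OO$ form a cocompact lattice $\OO^1\subset\SL_2(\R)$. An \emph{arithmetic surface} is a quotient $X=\Gamma\backslash\HH$, where $\Gamma\ni-1$ has finite index in $\OO^1$ and $\Gamma/\{\pm1\}$ is torsion free. It is a \emph{congruence surface} if, for some non-zero ideal $\fn$ of $\oo$, the group $\Gamma$ contains all $\gamma\in\OO^1$ with $\gamma\equiv1\bmod\fn\OO$. Every compact surface which is arithmetic in the wider sense of commensurability has a finite cover that is arithmetic in our sense. Implied constants may depend on $X$ and $f$.

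\subsection{Counting traces}
We embed $K$ in $\R^d$ by $t\mapsto(t,t')$. A \emph{box} is a product of $d$ intervals.

\begin{lem}\label{lem:box}
Let $\fq$ be a fractional ideal. A box of volume $v$ contains
\[
\frac{v}{\sqrt{D_K}\,\Nm\fq}+O\Big(1+\big(v/\Nm\fq\big)^{1-1/d}\Big)
\]
points of any coset of $\fq$. If it is centered at $0$, it contains $O(v/\Nm\fq)$ non-zero points of $\fq$.
\end{lem}

\begin{proof}
Apply a diagonal matrix of determinant one taking the box to a cube. The product of the coordinates of a non-zero point of $\fq$ is at least $\Nm\fq$ in absolute value. So the new lattice has shortest vector $\gg(\Nm\fq)^{1/d}$, and hence a fundamental domain of diameter $O((\Nm\fq)^{1/d})$. Both claims follow.
\end{proof}

Call a function $b$ on $\oo$ \emph{periodic} if it factors through $\oo/\fq$ for some $\fq\ne0$, and let $\langle b\rangle$ be its mean. By Lemma~\ref{lem:box}, for Riemann integrable $\Phi$ of compact support,
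\begin{equation}\label{eq:equi}
\sum_{t\in\oo,\ 0<t\le x}b(t)\Phi(t')=\frac{\langle b\rangle\, x}{\sqrt{D_K}}\int_{\R^{d-1}}\Phi+o(x).
\end{equation}
Taking norms of differences also shows that the elements $t$ of a fixed fractional ideal, with $t'$ in a fixed bounded set, are $\gg1$ apart in $\R$.

The positive traces of hyperbolic elements of $\OO^1$ lie in
\[
\Tr=\{t\in\oo:\ t>2,\ t'\in(-2,2)^{d-1}\}.
\]
For real $t\ge2$ define $\ell_t\ge0$ by $2\cosh(\ell_t/2)=t$. For $t\in\Tr$, the field $F_t=K(\sqrt{t^2-4})$ is a quadratic extension of $K$ with two real and $d-1$ complex places, and $e^{\ell_t/2}$ is a unit of $F_t$ of relative norm one. Such units form a group of rank one. Hence the $\ell_t$ with $F_t=F$ are the positive multiples of a single number $\ell_F\gg1$, and
\begin{equation}\label{eq:pell}
\#\{t\in\Tr:\ t\le x,\ F_t=F\}\ll\log x\qquad\text{uniformly in }F.
\end{equation}

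\subsection{The multiplicities}
Let $\Gamma_t$ be the set of elements of $\Gamma$ of trace $t\in\Tr$. If $\Lambda$ is a lattice commensurable with $\Gamma$ and $\gamma\in\Gamma_t$, let $\ell_\Lambda(\gamma)$ be the translation length of a generator of the centralizer of $\gamma$ in $\Lambda$ (modulo $\pm1$). Put
\[
\mu(t)=\frac1{\sqrt{t^2-4}}\sum_{\gamma\in\Gamma_t/\Gamma}\ell_\Gamma(\gamma),
\qquad
\Phi_0(t')=\prod_{j=2}^d\big(4-(t^{(j)})^2\big)_+^{1/2},
\]
where the sum is over conjugacy classes, that is, over oriented closed geodesics of length $\ell_t$. For a function $c$ on $\Tr$ set
\[
\|c\|_{p,x}=\Big(\frac1x\sum_{t\in\Tr,\ t\le x}|c(t)|^p\Big)^{1/p},\qquad
\|c\|_p=\limsup_{x\to\infty}\|c\|_{p,x}.
\]

\begin{prop}\label{prop:mult}
For every arithmetic surface,
\[
\sum_{t\le x}\mu(t)\sim2x,\qquad\|\mu\|_2<\infty,\qquad\mu(t)\ll_\varepsilon t^\varepsilon .
\]
For a congruence surface and any $\eta>0$, there is a periodic function $b$ with $\|\mu-b\Phi_0\|_2<\eta$.
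\end{prop}

The proof needs two lemmas. In them $\Gamma$ is a congruence subgroup of level $\fn$, possibly with torsion, and $S$ is the set of primes that divide $2\fn$ or ramify in $B$. For $\fa$ coprime to $S$ let $\psi_t(\fa)=\big(\frac{t^2-4}{\fa}\big)$ be the Jacobi symbol, and let $\psi_t(\fa)=0$ otherwise. Call a function on $\Tr$ \emph{local} if it is the restriction of a bounded, locally constant function on a finite product $\prod_\fp(\oo_\fp\setminus\{\pm2\})$. The first lemma is a form of Eichler's formula for embedding numbers.

\begin{lem}\label{lem:formula}
There are local functions $J\ge0$ and $r_\fp$, $\fp\notin S$, with $0\le r_\fp\le2/\Nm\fp$ and $r_\fp(t)=0$ unless $\fp^2\mid t^2-4$, such that
\begin{equation}\label{eq:formula}
\mu(t)=\Phi_0(t')\,J(t)\,L(1,\psi_t)\prod_{\fp\notin S}\big(1+r_\fp(t)\big)
\end{equation}
whenever $F_t$ lies outside a finite set of fields. For all $t\in\Tr$, the left side is at most a constant times the right side.
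\end{lem}

\begin{proof}
Suppose $\Lambda$ is commensurable with $\Gamma$ and preserves $\Gamma_t$ under conjugation. By counting orbits, the quantity
\begin{equation}\label{eq:invariant}
\frac1{\area(\Lambda\backslash\HH)}\sum_{\gamma\in\Gamma_t/\Lambda}\ell_\Lambda(\gamma)
\end{equation}
is unchanged on passing to a subgroup of finite index. So it does not depend on $\Lambda$, and we may choose $\Lambda$ conveniently.

A hat denotes finite adeles. Let $G=B^\times/K^\times$ and $\widehat G=\widehat B^\times/\widehat K^\times$, and let $G_+\subset G$ consist of the elements of positive reduced norm. Let $U\subset\widehat G$ be the image of $\{x\in\widehat\OO^\times:x\equiv1\bmod\fn\}$, and give it volume one. The set $C=\Gamma+\fn\widehat\OO$ is invariant under conjugation by $U$, and its elements of norm one in $B$ are exactly those of $\Gamma$. We take $\Lambda=G_+\cap U$. By strong approximation, $G_+U$ is the kernel of the reduced norm map from $\widehat G$ onto the finite group
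\[
\Cl=\widehat K^\times\big/K_+^\times\,\widehat K^{\times2}\nrd(U),
\]
where $K_+^\times$ is the group of totally positive elements.

Suppose that $B$ contains an element $\gamma_t$ of trace $t$ and norm one, and identify $F=F_t$ with $K(\gamma_t)$. Put $H=F^\times/K^\times$, $H_+=H\cap G_+$ and
\[
\mathcal G=\{g\in\widehat G:\ g^{-1}\gamma_tg\in C\}.
\]
By the Skolem--Noether theorem, and since $F$ has elements of negative norm, every element of $\Gamma_t$ is conjugate to $\gamma_t$ under $G_+$. So $\Gamma_t/\Lambda$ is identified with $H_+\backslash(\mathcal G\cap G_+U)/U$. Letting $H_+$ act on $\R$ by translation along the axis of $\gamma_t$, we get
\begin{equation}\label{eq:adelic}
\sum_{\gamma\in\Gamma_t/\Lambda}\ell_\Lambda(\gamma)=\vol\Big(H_+\backslash\big(\R\times(\mathcal G\cap G_+U)\big)\Big).
\end{equation}
This is at most
\begin{equation}\label{eq:total}
\vol\big(H_+\backslash(\R\times\mathcal G)\big)=\vol\big(H_+\backslash(\R\times\widehat H)\big)\,\vol(\widehat H\backslash\mathcal G).
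\end{equation}
By class field theory, $\widehat H$ maps onto $\Cl$ unless the quadratic character $\chi$ of $F/K$ is a character of $\Cl$, which excludes finitely many $F$. When it does map onto $\Cl$, left translation by $\widehat H$ shows that all the fibres over $\Cl$ have the same volume, so that \eqref{eq:adelic} equals \eqref{eq:total} divided by $|\Cl|$.

It remains to evaluate \eqref{eq:total}. At each prime, give volume one to the image in $H_\fp$ of the units of $F_\fp$. All our fields $F$ have the same signature, so the analytic class number formulas for $F$ and $K$ give
\[
\vol\big(H_+\backslash(\R\times\widehat H)\big)=c_K(\Nm\mathfrak d)^{1/2}L(1,\chi),
\]
where $\mathfrak d$ is the discriminant of $F/K$. Write $(t^2-4)=\mathfrak d\mathfrak f^2$, with $\mathfrak f$ the conductor of $\oo[\gamma_t]$. Then
\[
(\Nm\mathfrak d)^{1/2}=\sqrt{t^2-4}\;\Phi_0(t')/\Nm\mathfrak f .
\]
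Let $q=\Nm\fp$ and $k=v_\fp(\mathfrak f)$. For $\fp\notin S$, the lattices in $F_\fp$ stable under $\gamma_t$ are the multiples of the orders of conductor $\fp^j$, $0\le j\le k$. Each order is counted with the index of its unit group, so the factor of $\vol(\widehat H\backslash\mathcal G)$ at $\fp$ is
\[
I_\fp=1+\sum_{j=1}^kq^j\big(1-\chi(\fp)/q\big).
\]
The total contribution of $\fp$ is therefore
\[
\frac{q^{-k}I_\fp}{1-\chi(\fp)/q}=\sum_{j=0}^{k-1}q^{-j}+\frac{q^{-k}}{1-\chi(\fp)/q}.
\]
If $k=0$ this is the Euler factor of $L(1,\psi_t)$. If $k\ge1$ then $\fp^2\mid t^2-4$ and $\psi_t(\fp)=0$, and the expression has the form $1+r_\fp(t)$ with $0\le r_\fp(t)\le1/(q-1)$.

We collect the constants and the contribution of $S$ in $J(t)$. We set $J(t)=0$ if some $B_\fp$ has no element of trace $t$ and norm one; by Hasse's criterion this happens exactly when $\gamma_t$ does not exist. Since $C\subset\widehat\OO$, the volume at $S$ is $O(\prod_{\fp\in S}q^k)$: use the formula for $I_\fp$ where $B_\fp$ is split, and compactness of $G_\fp$ where it is not. So $J$ is bounded. Finally, as $t$ varies $\fp$-adically near a point other than $\pm2$, we may vary $\gamma_t$ continuously in a fixed quadratic subalgebra of $B_\fp$, keeping $\oo_\fp[\gamma_t]$ fixed. The condition defining $\mathcal G$ is then tested on a fixed compact subset of $H_\fp\backslash G_\fp$, where it is locally constant in $t$. So $J$ and the $r_\fp$ are local.
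\end{proof}

\begin{lem}\label{lem:tail}
Let $R_M(t)=\sum_{M<\Nm\fa\le2M}\psi_t(\fa)/\Nm\fa$. There is $c>0$ such that $\|R_M\|_{2,x}\ll M^{-c}$, uniformly in $M\ge1$ and $x\ge3$. Moreover $L(1,\psi_t)\ll\log t$.
\end{lem}

\begin{proof}
We use a weak form of Landau's extension of the P\'olya--Vinogradov inequality \cite{Landau}: for a non-principal ray class character $\psi$ to the modulus $\fq$, and $\kappa=1/(d+1)$,
\begin{equation}\label{eq:landau}
\sum_{\Nm\fa\le y}\psi(\fa)\ll\Nm\fq\cdot y^{1-\kappa}.
\end{equation}
For $t\le x$ this applies to $\psi_t$ with $\Nm\fq\ll x^2$. If $M\ge x^{5/\kappa}$, it gives $R_M(t)\ll M^{-\kappa/2}$. Since always $R_M\ll1$, we also get the bound for $L(1,\psi_t)$.

Next let $M\le x^{1/(3d)}$. The function $t\mapsto\psi_t(\fc)$ is periodic modulo $\fc$, and for a prime $\fc=\fp\notin S$ its mean is $-1/\Nm\fp$. So in general its mean is at most $1/\Nm\fc_1$ in absolute value, where $\fc_1$ is the product of the primes dividing $\fc$ exactly once. There are $O(M)$ squarefull ideals of norm at most $4M^2$. Opening the square and using Lemma~\ref{lem:box} and the divisor bound,
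\[
\|R_M\|_{2,x}^2\ll M^{-2+\varepsilon}\sum_{\Nm\fc\le4M^2}\frac1{\Nm\fc_1}+M^2x^{-1/d}\ll M^{-1+2\varepsilon}.
\]

In the remaining range we use Linnik's device of applying a large sieve inequality to a high power. Let $k=O(1)$ be the least integer with $M^k\ge x^{5/\kappa}$, and put $y=(2M)^k$. Then $R_M(t)^k=\sum_{\Nm\fc\le y}a_\fc\psi_t(\fc)$ with $\sum|a_\fc|^2\ll x^\varepsilon/y$. Consider the Gram matrix $\sum_{\Nm\fc\le y}\psi_s(\fc)\psi_t(\fc)$, indexed by $s,t\in\Tr$ up to $x$. Its entries are $O(y)$, and by \eqref{eq:landau} they are $O(x^4y^{1-\kappa})$ when $F_s\neq F_t$. By \eqref{eq:pell} its absolute row sums, and so its norm, are $O(y\log x)$. Hence $\sum_{t\le x}R_M(t)^{2k}\ll x^{2\varepsilon}$. H\"older's inequality gives $\|R_M\|_{2,x}\ll x^{-1/(4k)}$, which suffices as $M\le x^{5/\kappa}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:mult}]
The prime geodesic theorem says that $\sum_{t\le x}\mu(t)\sqrt{t^2-4}\sim x^2$, which gives the first claim.

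Let $\Gamma$ be a congruence group. Call $c$ \emph{limit periodic} if, for every finite $p$, it can be approximated in $\|\cdot\|_p$ by periodic functions. By H\"older's inequality this property passes to products. A local function is limit periodic: it is bounded, and it is periodic outside the classes $t\equiv\pm2\bmod\fp^n$ for finitely many $\fp$, whose density tends to zero as $n\to\infty$.

By Lemma~\ref{lem:tail} and the bound $R_M\ll1$, we have $\|R_M\|_{p,x}\ll M^{-2c/p}$ for $p\ge2$. Summing over $M=2^j$ shows that $L(1,\psi_t)$ is limit periodic.

Expand the product in \eqref{eq:formula} as a sum of $r_\fa=\prod_{\fp\mid\fa}r_\fp$ over squarefree $\fa$. If $r_\fa(t)\ne0$ for some $t\le x$, then $\fa^2\mid t^2-4$, so $\Nm\fa\ll x$. The number of such $t$ is $\ll(\Nm\fa)^\varepsilon(1+x/\Nm\fa^2)\ll x(\Nm\fa)^{\varepsilon-1}$. Therefore $\|r_\fa\|_{p,x}\ll(\Nm\fa)^{-1-1/(2p)}$ uniformly in $x$. This is summable, so the product is limit periodic.

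The right side of \eqref{eq:formula} is $O(t^\varepsilon)$, and by \eqref{eq:pell} the excluded fields account for only $O(\log x)$ values $t\le x$. This proves all the claims for congruence groups. For general $\Gamma$, the invariance of \eqref{eq:invariant}, applied to the elements of trace $t$ in $\OO^1$, gives $\mu_\Gamma\le[\OO^1:\Gamma]\,\mu_{\OO^1}$, and the upper bounds follow.
\end{proof}

\section{Reduction to a zeta sum}\label{sec:reduction}

\subsection{An expansion}
Selberg's trace formula reads
\begin{equation}\label{eq:trace}
N_{L,\tau}-\overline N_{L,\tau}=\frac2L\sum_{t\in\Tr}\mu(t)\,\widehat f\Big(\frac{\ell_t}L\Big)\cos(\tau\ell_t).
\end{equation}
The sum runs up to $Y=2\cosh(L/2)$. It is convenient to make the weight monotone. Define
\[
W(y)=\widehat f\big(\max(\ell_y/L,u_0)\big),\qquad V=\int_0^\infty W(y)^2dy,
\]
where $\ell_y=0$ for $0<y<2$. Then $W$ is non-negative, non-increasing, bounded independently of $L$, and vanishes beyond $Y$. Since $\widehat f>0$ on $[u_0,1)$,
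\begin{equation}\label{eq:V}
V=Y^{1+o(1)}\qquad(L\to\infty).
\end{equation}
For a function $c$ on $\Tr$ we set
\[
D_c(\tau)=\sum_{t\in\Tr}c(t)W(t)e^{i\tau\ell_t}.
\]

For fixed $u>0$, the function $W(y)W(uy)$ is bounded and non-increasing, with integral $O(V)$. So by partial summation, if $\sum_{t\le x}c(t)=\beta x+o(x)$ then
\begin{equation}\label{eq:partial}
\sum_tc(t)W(t)W(ut)=\beta\int_0^\infty W(y)W(uy)\,dy+o(V).
\end{equation}
The same holds with $\le$, or with $\ge$, in both hypothesis and conclusion.

\subsection{The variance}
We use the inequality of Montgomery and Vaughan \cite{MV}: if the real numbers $\lambda_n$ are at least $\delta$ apart, then
\begin{equation}\label{eq:MV}
\E_T\Big(\sum a_ne^{i\lambda_n\tau}\cdot\overline{\sum b_ne^{i\lambda_n\tau}}\Big)=\sum a_n\overline{b_n}+O\Big(\frac{\|a\|_{\ell^2}\|b\|_{\ell^2}}{\delta T}\Big).
\end{equation}
The frequencies $\pm\ell_t$ with $t\in\Tr$, $t\le Y$, are $\gg1/Y$ apart. From now on $L\to\infty$ and $Y\le c_0T$ for a small constant $c_0=c_0(X)$; this covers all three theorems. For a fixed function $c$, \eqref{eq:partial} and \eqref{eq:MV} give
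\begin{equation}\label{eq:L2}
\E_T|D_c|^2\ll\big(\|c\|_2^2+o(1)\big)V.
\end{equation}

By Proposition~\ref{prop:mult} and the Cauchy--Schwarz inequality, $\sum_{t\le x}\mu(t)^2\asymp x$ for large $x$. The terms of \eqref{eq:trace} in which the weight differs from $W(t)$ have $t\ll Y^{u_0}$, and $Y^{u_0}=o(V)$. Hence
\begin{equation}\label{eq:Z}
\sigma\asymp\frac{\sqrt V}L,\qquad \E_T\Big|Z-\frac2{L\sigma}\re D_\mu\Big|^2\to0,
\end{equation}
with constants in the first relation that depend only on $X$ once $L$ is large. Integrating \eqref{eq:trace} term by term also gives $\E_TZ\ll\sqrt Y/T\to0$.

\subsection{A periodic approximation}
We will deduce Theorem~\ref{thm:main} from the following statement.

\begin{prop}\label{prop:collapse}
Assume \eqref{eq:range}. For every periodic function $b$,
\[
\E_T|D_{b\Phi_0}|=o(\sqrt V).
\]
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For (ii), choose $b$ with $\|\mu-b\Phi_0\|_2<\eta$. Then \eqref{eq:L2}, \eqref{eq:Z} and Proposition~\ref{prop:collapse} give $\limsup\E_T|Z|\ll\eta$, and $\eta$ is arbitrary.

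For (i), we correlate $Z$ with $D_{\Phi_0}$. The density of the $t\in\Tr$ with $\Phi_0(t')<\eta$ tends to zero with $\eta$. As $\|\mu\|_2<\infty$, for small $\eta$ they carry at most half of $\sum_{t\le x}\mu(t)$. So $\sum_{t\le x}\mu(t)\Phi_0(t')\gg x$. Since $Y/T\to0$, it follows from \eqref{eq:partial}, \eqref{eq:MV} and \eqref{eq:Z} that
\[
\big|\E_T\big(Z\,\overline{D_{\Phi_0}}\big)\big|\gg\sqrt V .
\]
By Proposition~\ref{prop:collapse} there are sets $\Omega_T\subset[T,2T]$, of probability $o(1)$, outside which $D_{\Phi_0}=o(\sqrt V)$ uniformly. The correlation must therefore come from $\Omega_T$, and the Cauchy--Schwarz inequality with \eqref{eq:L2} gives $\E_T(Z^2\mathbf 1_{\Omega_T})\ge c$ for some $c=c(X)>0$. Thus $\E_T\min(Z^2,R)\le1-c+o(1)$ for every fixed $R$. Passing to a limiting distribution and letting $R\to\infty$ proves (i).
\end{proof}

\begin{remark}
Lemmas~\ref{lem:formula} and~\ref{lem:tail} use only that the lattices have finite covolume, so they apply to $\SL_2(\Z)$. For that group the elliptic, parabolic and continuous terms of the trace formula add $O(\log T)$ to \eqref{eq:trace}, cf.\ \cite{RCLT}, while $\sigma$ exceeds a power of $T$ in the range \eqref{eq:range}. So Theorem~\ref{thm:main}(ii) holds for the modular surface.
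\end{remark}

\section{Working with the zeta sum}

In this section we prove Proposition~\ref{prop:collapse}. Throughout, $b$ is fixed and \eqref{eq:range} holds.

\subsection{A multiplicative phase}
Put $a(t)=b(t)\Phi_0(t')W(t)$ for positive $t\in\oo$, and $a(t)=0$ for all other $t\in K$. Let
\[
\mathcal D(\tau)=\sum_ta(t)\,t^{2i\tau}.
\]
We claim that $\E_T|D_{b\Phi_0}-\mathcal D|^2=o(V)$. Fix $\rho<1$ with $\rho(1+\varepsilon)>1$, so that $TY^{-2\rho}\to0$. In either sum, the terms $t\le Y^\rho$ have mean square $O(Y^\rho)=o(V)$. For $t>Y^\rho$ we have $\theta_t:=\ell_t-2\log t\ll Y^{-2\rho}$, and the difference of the two sums over this range is
\[
\sum_{k\ge1}\frac{(i\tau)^k}{k!}\sum_{t>Y^\rho}a(t)\theta_t^k\,t^{2i\tau}.
\]
Applying \eqref{eq:MV} to each inner sum bounds the $L^2$ norm of this by $O(TY^{-2\rho}\sqrt V)$, which proves the claim. So we must show that $\E_T|\mathcal D|=o(\sqrt V)$.

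\subsection{Measures on the infinite torus}
Let $S$ now be a finite set of primes which generates the class group of $K$ and contains the divisors of the period of $b$. Let $\fp_1,\fp_2,\dots$ be the other primes, and $q_j=\Nm\fp_j$. We can choose $\pi_j\in K$ with $(\pi_j)=\fp_j\fa_j$, where $\fa_j$ lies in a fixed finite set of fractional ideals supported on $S$. Multiplying by a unit, we arrange by Dirichlet's unit theorem that
\begin{equation}\label{eq:pi}
\pi_j>0,\qquad\pi_j\asymp q_j,\qquad|\pi_j^{(i)}|\asymp1\quad(2\le i\le d).
\end{equation}
The $\pi_j$ are multiplicatively independent. Hence the distribution of
\[
z(\tau)=(\pi_j^{2i\tau})_{j\ge1}\in\TT^\infty
\]
tends to Haar measure as $T\to\infty$. Define a measure $m_T$ on $\TT^\infty$ by
\[
\int h\,dm_T=\frac1V\,\E_T\big(h(z(\tau))\,|\mathcal D(\tau)|^2\big).
\]

To describe its limits, let $K_S=\prod_{\fp\in S}K_\fp$, and regard the positive elements of $K$ as lying in the locally compact group
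\[
\mathcal A=\R_{>0}\times(\R^\times)^{d-1}\times K_S^\times .
\]
For a unitary character $\omega$ of $\mathcal A$, let $P_\omega$ be the probability measure on $\TT^\infty$ under which the coordinates are independent, with the Poisson kernel densities given by
\[
\int z_j^n\,dP_\omega=q_j^{-|n|/2}\,\omega(\pi_j)^n,\qquad n\in\Z .
\]

\begin{lem}\label{lem:limit}
Every sequence $T\to\infty$ has a subsequence along which $m_T$ converges weakly to $m=\int P_\omega\,d\nu(\omega)$, for some finite measure $\nu$ on the dual group of $\mathcal A$.
\end{lem}

\begin{lem}\label{lem:singular}
There is a Borel set $\mathcal N\subset\TT^\infty$ of Haar measure zero such that $P_\omega(\mathcal N)=1$ for every $\omega$.
\end{lem}

The point of Lemma~\ref{lem:singular} is that a single null set serves for uncountably many $\omega$.

\begin{proof}[Proof of Proposition~\ref{prop:collapse}]
It suffices to argue along a subsequence as in Lemma~\ref{lem:limit}. By Lemma~\ref{lem:singular}, $m$ is singular with respect to Haar measure. So for $\eta>0$ there is a continuous $h:\TT^\infty\to[0,1]$ with Haar integral less than $\eta$ and $\int(1-h)\,dm<\eta$. Split $|\mathcal D|$ using $h(z(\tau))$ and $1-h(z(\tau))$, and apply the Cauchy--Schwarz inequality to each part:
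\[
\E_T|\mathcal D|\le\big(\E_T|\mathcal D|^2\big)^{1/2}\big(\E_T\,h(z(\tau))\big)^{1/2}+\Big(V\int(1-h)\,dm_T\Big)^{1/2}.
\]
For large $T$ this is $O(\sqrt{\eta V})$, and $\eta$ is arbitrary.
\end{proof}

\subsection{The limiting measure}
\begin{proof}[Proof of Lemma~\ref{lem:limit}]
We compute Fourier coefficients. Fix integers $n_j$, almost all zero, and put $u=\prod\pi_j^{n_j}$. As $t$ runs over the support of $a$, the numbers $t$ and $ut$ lie in a fixed fractional ideal, are $O(Y)$, and have bounded other conjugates. So the logarithms of any two distinct ones are $\gg_u1/Y$ apart. Since $Y/T\to0$, \eqref{eq:MV} gives
\[
\int\prod_jz_j^{n_j}\,dm_T=\frac1V\,\E_T\big(u^{2i\tau}|\mathcal D|^2\big)=\frac1V\sum_ta(t)\overline{a(ut)}+o(1).
\]
Regard $b$ as a locally constant function on $K_S$ supported on $\prod_{\fp\in S}\oo_\fp$, and give that set measure one. Outside $S$, the integrality of $ut$ is the condition that $\fp_j^{-n_j}\mid t$ whenever $n_j<0$. By \eqref{eq:equi}, \eqref{eq:partial} and the Chinese remainder theorem, the last sum is $o(V)$ plus
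\[
\frac{\prod_{n_j<0}q_j^{n_j}}{\sqrt{D_K}}\int_0^\infty W(y)W(uy)\,dy\int_{\R^{d-1}}\Phi_0(y)\Phi_0(u'y)\,dy\int_{K_S}b(y)\overline{b(uy)}\,dy .
\]
Let $\|u\|$ be the product of the normalized absolute values of $u$ at the infinite places and at $S$. By the product formula $\|u\|=\prod q_j^{n_j}$, so
\[
\prod_{n_j<0}q_j^{n_j}=\|u\|^{1/2}\prod_jq_j^{-|n_j|/2}.
\]
The factor $\|u\|^{1/2}$ turns the three integrals into diagonal matrix coefficients of the unitary action of $\mathcal A$ by dilations. We conclude that
\[
\int\prod_jz_j^{n_j}\,dm_T=\varphi_L(u)\,\varphi(u)\prod_jq_j^{-|n_j|/2}+o(1),
\]
where $\varphi$ is a fixed continuous positive definite function on $\mathcal A$, and
\[
\varphi_L(u)=\frac{\sqrt u}V\int_0^\infty W(y)W(uy)\,dy
\]
is a positive definite function of the first coordinate, with $\varphi_L(1)=1$.

Since $W$ is non-increasing, $\varphi_L(u)=\varphi_L(1/u)\ge\sqrt u$ for $u\le1$. Together with the inequality $|\varphi_L(u)-\varphi_L(v)|^2\le2-2\varphi_L(u/v)$, this shows that the $\varphi_L$ are equicontinuous. So along a subsequence, $\varphi_L\varphi$ converges to a continuous positive definite function on $\mathcal A$. By Bochner's theorem the limit is $\int\omega(u)\,d\nu(\omega)$ for a finite measure $\nu$. The Fourier coefficients of $m_T$ then converge to those of $\int P_\omega\,d\nu(\omega)$, as required.
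\end{proof}

\subsection{A barrier}
\begin{proof}[Proof of Lemma~\ref{lem:singular}]
Let $r=d+|S|$, and let $\lambda:\mathcal A\to\R^r$ be the vector of logarithms of the absolute values. The group $\mathcal A$ is the product of $\R^d\times\Z^{|S|}$ and the compact metrizable group $\ker\lambda$. So every character has the form $\omega=\omega_0e^{iy\cdot\lambda}$, with $\omega_0$ in a fixed countable set and $y\in\R^r$. It therefore suffices to find a null set that serves for one $\omega_0$ and all $y$ in a cube $Q$. After rotating the coordinates $z_j$ we may take $\omega_0=1$.

Put $\lambda_j=\lambda(\pi_j)$. By \eqref{eq:pi} and the choice of the $\fa_j$, its first coordinate is $O(\log q_j)$ and the others are $O(1)$. For $k\ge1$ and $y\in\C^r$ define
\[
\Sigma_k(z,y)=\sum_{\log q_j\le e^k}\frac{z_je^{-iy\cdot\lambda_j}}{\sqrt{q_j}},
\]
and let
\[
\mathcal N=\Big\{z:\ \limsup_{k\to\infty}\frac{\max_{y\in Q}\re\Sigma_k(z,y)-k}{\sqrt k}>0\Big\}.
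\]
We will use Mertens' estimates in the form
\[
\sum_{\log q_j\le e^k}\frac1{q_j}=k+O(1),\qquad\sum_{\log q_j\le e^k}\frac{\log q_j}{q_j}\ll e^k .
\]

First let $z$ have law $P_\omega$, with $\omega=e^{iy\cdot\lambda}$ and $y\in Q$. The variables $\re(z_je^{-iy\cdot\lambda_j})$ are independent and bounded, with mean $q_j^{-1/2}$ and variance $(1-1/q_j)/2$. So $\re\Sigma_k(z,y)$ has mean $k+O(1)$ and variance $k/2+O(1)$, and is asymptotically normal. It follows that the event
\[
\limsup_{k\to\infty}\frac{\re\Sigma_k(z,y)-k}{\sqrt k}\ge1
\]
has positive probability. It is a tail event, so it has probability one. Thus $P_\omega(\mathcal N)=1$.

Now let $z$ be Haar distributed. Let $Q_k$ be the set of $y\in\C^r$ whose real part is within distance $1$ of $Q$ in each coordinate, and which satisfy $|\im y_1|\le e^{-k}$ and $|\im y_i|\le1/k$ for $i\ge2$. For $y\in Q_k$ and $\log q_j\le e^k$,
\[
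|e^{-iy\cdot\lambda_j}|^2=1+O\big(e^{-k}\log q_j+1/k\big).
\]
For $w\in\C$ we have $\E|e^{wz_j}|^2=\sum_n|w|^{2n}/n!^2\le e^{|w|^2}$. Hence, uniformly on $Q_k$,
\[
\E\big|e^{\Sigma_k(z,y)}\big|^2\le\exp\Big(\sum_{\log q_j\le e^k}\frac{|e^{-iy\cdot\lambda_j}|^2}{q_j}\Big)\ll e^k .
\]
The function $e^{\Sigma_k}$ is entire in $y$. So at a point of $Q$, its squared modulus is at most its average over the polydisc of radii $e^{-k},1/k,\dots,1/k$. This polydisc lies in $Q_k$, and the ratio of the volume of $Q_k$ to its volume is $O(e^kk^{r-1})$. Therefore
\[
\E\max_{y\in Q}\big|e^{\Sigma_k(z,y)}\big|^2\ll e^{2k}k^{r-1}.
\]
By Markov's inequality and the Borel--Cantelli lemma, almost surely
\[
\max_{y\in Q}\re\Sigma_k(z,y)\le k+\tfrac{r+1}2\log k
\]
for all large $k$. So $\mathcal N$ has Haar measure zero.
\end{proof}

Proposition~\ref{prop:collapse}, and with it Theorem~\ref{thm:main}, is now proved.

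\section{The other ranges}

\subsection{Wide windows}
We prove Theorem~\ref{thm:wide} by the method of \cite{RCLT}, using cumulants as in \cite{RW}. Group the terms of \eqref{eq:trace} according to the field $F_t$:
\[
N_{L,\tau}-\overline N_{L,\tau}=\sum_F\xi_F(\tau\ell_F).
\]
Each $\xi_F$ is a trigonometric polynomial of mean zero. By \eqref{eq:pell} and Proposition~\ref{prop:mult} we have $\sup|\xi_F|\ll Y^\varepsilon$, whereas $\sigma=Y^{1/2+o(1)}$ by \eqref{eq:V} and \eqref{eq:Z}.

The $\ell_F$ are linearly independent over $\Q$. Indeed, an element $s$ of $\operatorname{Gal}(\overline K/K)$ raises the unit $e^{\ell_F/2}$ to the power $\chi_F(s)=\pm1$, where $\chi_F$ is the character of $F/K$. So these units are eigenvectors in $\overline K^\times\otimes\Q$ for distinct characters.

Now fix $k$ and expand the $k$-th power of \eqref{eq:trace}. Its frequencies are $\pm\ell_{t_1}\pm\dots\pm\ell_{t_k}=2\log\beta$, where $\beta$ is a unit of degree at most $2^kd$, all of whose conjugates are at most $Y^k$ in absolute value. If $\beta\ne1$ then $\beta-1$ has norm at least one in absolute value, so $|\log\beta|\ge e^{-O_k(L)}$. The non-zero frequencies thus contribute $e^{O_k(L)}/T=o(1)$ to the average. By linear independence, the zero frequencies give the $k$-th moment of $\sum_F\xi_F(\vartheta_F)$, where the $\vartheta_F$ are independent and uniform modulo $2\pi$. This sum has variance $\sigma^2+o(1)$, and for $k\ge3$ its $k$-th cumulant is
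\[
\ll_k\sum_F\E|\xi_F|^k\ll Y^{(k-2)\varepsilon}\sigma^2=o(\sigma^k).
\]
So the moments of $Z$ converge to the Gaussian moments, proving Theorem~\ref{thm:wide}.

\subsection{The lower threshold}
From now on $\widehat f(u)\sim a(1-u)^m$. Put $c_L=a(2/L)^m$ and $w(y)=(\log\frac1y)_+^m$. Then
\begin{equation}\label{eq:shape}
W(Yy)/c_L\to w(y),\qquad W(Yy)/c_L\ll1+w(y),\qquad V\asymp c_L^2Y,
\end{equation}
where the convergence is uniform on compact subsets of $(0,\infty)$.

To prove Theorem~\ref{thm:sharp}(i), let $I$ be the set of $t\in\Tr$ with $Y/4<t\le Y/2$ and $|t^{(j)}|\ge\eta$ for all $j\ge2$. By Proposition~\ref{prop:mult} we can fix $\eta>0$ so that $\sum_{t\in I}\mu(t)\gg Y$. Put $\Delta(\tau)=\sum_{t\in I}e^{i\tau\ell_t}$. Then $|\E_T(Z\overline\Delta)|\gg\sqrt Y$ by \eqref{eq:MV}, \eqref{eq:Z} and \eqref{eq:shape}. On the other hand, H\"older's inequality gives
\[
|\E_T(Z\overline\Delta)|\le(\E_T|Z|)^{1/2}(\E_TZ^2)^{1/4}(\E_T|\Delta|^4)^{1/4}.
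\]
So Theorem~\ref{thm:sharp}(i) follows from:

\begin{lem}
If $L\le(1-\varepsilon)\log T$ then $\E_T|\Delta|^4\ll Y^2$.
\end{lem}

\begin{proof}
Put $\delta=Y/\sqrt T\ll T^{-\varepsilon/2}$. For $(t_1,t_2)\in I^2$ let $s=\ell_{t_1}+\ell_{t_2}$ and $v=\ell_{t_1}-\ell_{t_2}=O(1)$, so that
\begin{equation}\label{eq:product}
t_1t_2=2\cosh(s/2)+2\cosh(v/2).
\end{equation}
Divide $I^2$ into $O(1)$ classes, in each of which $v$ has constant sign and $2\cosh(v/2)$ varies by at most $8^{-d}$. It suffices to bound the mean square of the part of $\Delta^2$ coming from one class. Majorize the indicator function of $[T,2T]$ by a Fej\'er kernel. The mean square is then at most a constant times the number of pairs $(t_1,t_2)$, $(t_3,t_4)$ in the class, with parameters $(s,v)$ and $(\tilde s,\tilde v)$, for which $|s-\tilde s|\le1/T$.

For these, \eqref{eq:product} gives $|t_1t_2-t_3t_4|\le8^{-d}+O(\delta^2)$. The other conjugates of $t_1t_2-t_3t_4$ are less than $8$ in absolute value, so its norm is less than one, and $t_1t_2=t_3t_4$. Now \eqref{eq:product} gives $\cosh(v/2)-\cosh(\tilde v/2)\ll\delta^2$, hence $v-\tilde v\ll\delta$ and $\ell_{t_1}-\ell_{t_3}\ll\delta$. Thus $\xi=t_1/t_3=t_4/t_2$ satisfies $\xi-1\ll\delta$, and $\xi'$ is bounded.

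The value $\xi=1$ contributes $O(Y^2)$. Otherwise let $\fb$ be the denominator ideal of $\xi$. It contains $t_2$ and $t_3$, so $\Nm\fb\ll Y$. By Lemma~\ref{lem:box}, given $\fb$ there are $O((Y/\Nm\fb)^2)$ choices for $(t_2,t_3)$, and $O(\delta\,\Nm\fb)$ choices for the non-zero element $\xi-1$ of $\fb^{-1}$. Summing over $\fb$ gives $O(\delta Y^2\log Y)=o(Y^2)$.
\end{proof}

\subsection{The upper threshold}
Finally we prove Theorem~\ref{thm:sharp}(ii). Here $Y\sim e^{-A/2}T$. We first show that for fixed $A$ no variance escapes in the limit.

Let $\eta>0$. Approximate $\mu$ by $b\Phi_0$ as in Proposition~\ref{prop:mult}. Then approximate $\Phi_0$ uniformly by a smooth $\Phi$ compactly supported in $(-2,2)^{d-1}$, and $w$ in $L^2$ by a smooth $w_1$ compactly supported in $(0,1)$. By \eqref{eq:MV}--\eqref{eq:Z} and \eqref{eq:shape}, we can do this so that for large $T$, the variable $Z$ is within $\eta$ in $L^2$ of a bounded multiple of $Y^{-1/2}\re\mathcal D_1$, where
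\[
\mathcal D_1(\tau)=\sum_{t\in\oo}b(t)\Phi(t')w_1(t/Y)\,t^{2i\tau}.
\]
Here we replaced $e^{i\tau\ell_t}$ by $t^{2i\tau}$, which changes the sum by $O(1)$ since $t\asymp T$. By Poisson summation there is a fixed fractional ideal $\fq$ such that
\[
\mathcal D_1(\tau)\ll Y\sum_{\xi\in\fq}(1+|\xi'|)^{-d}\,\Big|\int w_1(y)e^{i(2\tau\log y-2\pi\xi Yy)}dy\Big| .
\]
The second derivative of the phase has size $\tau\asymp Y$, so the integral is $O(Y^{-1/2})$ by van der Corput's lemma. Once $|\xi|$ exceeds a constant, two integrations by parts bound it by $O((|\xi|Y)^{-2})$. Hence $\mathcal D_1(\tau)\ll\sqrt Y$ for all $\tau\in[T,2T]$, with a constant depending on $A$ and $\eta$.

So for each $\eta$, the variable $Z$ is eventually within $\eta$ in $L^2$ of a uniformly bounded variable. Thus $Z^2$ is uniformly integrable as $T\to\infty$, and every limiting distribution of $Z$ has mean zero and variance one.

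On the other hand,
\[
\lim_{A\to\infty}\ \limsup_{T\to\infty}\ \E_T|Z|=0 .
\]
Otherwise we could choose $A_n\to\infty$ and $T_n\ge e^{2A_n}$ contradicting Theorem~\ref{thm:main}(ii). So for large $A$, every limiting distribution has first absolute moment less than $\sqrt{2/\pi}$, and is not Gaussian. As the distributions of $Z$ are tight and their limits are non-degenerate, the assertion about $a_TZ+b_T$ follows from the convergence of types theorem. This completes the proof of Theorem~\ref{thm:sharp}.

\end{document}
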